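\documentclass[11pt]{article}
\usepackage{amssymb,latexsym,amsmath}
\usepackage[margin=1in]{geometry}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{claim}[lemma]{Claim}
\newtheorem{cor}[lemma]{Corollary}
\newcommand{\pf}{\noindent{\em Proof: }}
\newcommand{\epf}{\hfill\hbox{\rule{3pt}{6pt}}\medskip}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\GG}{\widetilde{\Gamma}}

\begin{document}

\title{Distance-regular graphs without Hamilton cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Pyber's conjecture that only finitely many distance-regular graphs have no Hamilton cycle.
\end{abstract}

\section{Introduction}

A {\it Hamilton cycle} of a graph is a cycle through all of its vertices, and a graph that has one is called {\it Hamiltonian}. The remaining terminology is collected in Section 2.

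The Petersen graph and the Coxeter graph are distance-regular but not Hamiltonian. In 2014, Pyber \cite{PyberHam} proved that all sufficiently large connected strongly regular graphs are Hamiltonian, and he conjectured \cite[Conjecture 1]{PyberHam} that the same holds for distance-regular graphs. By the theorem of Bang, Dubickas, Koolen and Moulton \cite{BDKM}, it is enough to consider graphs of large valency. Distance-regular graphs need not be vertex-transitive \cite{vDK}, so this is not a special case of Lov\'asz's problem on Hamilton paths.

Since then, strong sufficient conditions for Hamiltonicity have been found. Dragani\'c, Montgomery, Munh\'a Correia, Pokrovskiy and Sudakov \cite{DMMPS} showed that a $k$-regular graph is Hamiltonian if its non-trivial eigenvalues are at most a small constant times $k$ in absolute value. A bipartite version is proved in \cite{DKLMPS}. Brada\v{c} and Janzer \cite{BJ} treated $k$-regular graphs on $n$ vertices with normalised edge expansion $\gamma$ that are bipartite or $\gamma$-far from bipartite, provided that $k\geq(\gamma^{-1}\log n)^K$ for a large constant $K$. Together with Lemma \ref{gap} below, their theorem settles Pyber's conjecture for graphs of bounded diameter.

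For unbounded diameter these conditions can fail badly. The Odd graphs and the doubled Odd graphs, for instance, have valency $O(\log n)$ and second largest eigenvalue $k-O(1)$. Their Hamiltonicity was a long-standing problem, solved by constructions special to these graphs by M\"utze \cite{Mutze} (the middle levels conjecture) and by M\"utze, Nummenpalo and Walczak \cite{MNW}.

In this paper we prove Pyber's conjecture in full.

\begin{theorem}\label{main}
There exists a constant $k^*$ such that every distance-regular graph with valency at least $k^*$ is Hamiltonian. Consequently, only finitely many distance-regular graphs are not Hamiltonian.
\end{theorem}

Part of our argument is related to the study of distance-regular graphs without $4$-claws by Bang, Gavrilyuk and Koolen \cite{BGK}. They compare $k$ with $a_1$, obtain large cliques from the absence of claws, and use a clique to produce many independent vectors in an eigenspace. We use similar ideas in the first two cases below, with claws of unbounded size. Let $\Gamma$ be a distance-regular graph with valency $k$ and head $h$. We distinguish three cases:
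\begin{itemize}
\item[(C)] $(a_1+1)^2\geq 8kc_2$,
\item[(L)] $(a_1+1)^2<8kc_2$ and $h\geq 30$,
\item[(S)] $(a_1+1)^2<8kc_2$ and $h<30$.
\end{itemize}

In case (C), the graph has no large claws, and it is covered by cliques that are larger than the number of cliques on a vertex. This threshold goes back to Metsch \cite{Metsch}; see also Babai and Wilmes \cite{BW}. In Section \ref{sect-claws} we run a Hamilton cycle through these cliques.

In case (L), we apply an eigenspace argument to a tree of claws, as in Terwilliger's multiplicity bound \cite{Terwilliger}. We obtain many orthogonal vectors, each of which has a large inner product with one fixed vertex. In Section \ref{sect-long} we deduce that all eigenvalues other than $\pm k$ are $o(k)$, so that \cite{DKLMPS,DMMPS} apply.

Case (S) contains the Odd graphs and their doubles, and is treated in Section \ref{sect-short}. The bound on $a_1$ provides many short detours between nearby vertices (Subsection \ref{sub-detours}). We use them to correct fractional matchings when the expansion is poor (Subsection \ref{sub-weights}), and to build a cycle that can absorb other cycles (Subsection \ref{sub-spine}). In Subsection \ref{sub-cover} we cover the remaining vertices by cycles that it can absorb. The general strategy of combining an absorbing structure with matchings between layers is well known, and our switches are variants of those in \cite{HMMP,KO}.

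Our argument does not yield a list of the exceptions.

\section{Definitions and preliminaries}
\subsection{Definitions and notation}

Graphs are finite and simple, and we refer to \cite{bcn} for background. We write $d(x,y)$ for the distance, $x\sim y$ for adjacency, and $\Gamma_i(x)$ for the set of vertices at distance $i$ from $x$. An {\it $s$-claw} is an induced $K_{1,s}$. A {\it $j$-walk} is a walk of length $j$, an {\it arc} is a $1$-walk, and a {\it geodesic} is a shortest walk between its ends.

A connected graph $\Gamma$ with $n$ vertices and diameter $D$ is {\it distance-regular} if, for $y\in\Gamma_i(x)$, the numbers $c_i,a_i,b_i$ of neighbours of $y$ in $\Gamma_{i-1}(x),\Gamma_i(x),\Gamma_{i+1}(x)$ depend only on $i$. Its valency is $k=b_0$. The numbers $k_i=|\Gamma_i(x)|$ form a log-concave sequence. The number of $j$-walks between two vertices depends only on $j$ and their distance. For $D\geq2$, the {\it head} $h$ is the largest $i$ with $(c_i,a_i,b_i)=(c_1,a_1,b_1)$. This equality then holds for all $1\leq i\leq h$, and $h\leq D-1$.

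Let $A_i$ be the distance-$i$ matrix, and put $P=A_1/k$. The {\it standard sequence} of an eigenvalue $\theta$ of $A_1$ satisfies $u_0=1$, $u_1=\theta/k$ and
\begin{equation}\label{rec}
c_iu_{i-1}+a_iu_i+b_iu_{i+1}=\theta u_i\qquad(1\leq i\leq D).
\end{equation}
There are unit vectors $\hat x$, for $x\in V(\Gamma)$, with $\langle\hat x,\hat y\rangle=u_{d(x,y)}$ \cite[Proposition 4.4.1]{bcn}.

We write $\|\cdot\|$ for the maximum norm and $\|\cdot\|_2$ for the Euclidean norm. We use three probabilistic tools (see \cite{AS,McD}).
\begin{itemize}
\item {\it Chernoff's bound.} If $X$ is a sum of independent variables with values in $[0,b]$, then $\Pr(|X-\E X|\geq y)\leq2\exp\big(-y^2/(b(2\E X+y))\big)$.
\item {\it McDiarmid's inequality.} If $X$ is a function of independent variables, and changing the $j$th variable changes $X$ by at most $e_j$, then $\Pr(|X-\E X|\geq y)\leq2\exp(-2y^2/\sum_j e_j^2)$.
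\item {\it The local lemma.} If each event of a finite family has probability at most $1/(3\Delta)$ and is mutually independent of all but $\Delta$ of the events (itself included), then with positive probability none of them occurs.
\end{itemize}

\subsection{Basic results}

From now until the end of Section \ref{sect-short}, $\Gamma$ is a distance-regular graph with $D\geq2$ and $k\geq3$.

\begin{theorem}\label{known}
The following holds.
\begin{itemize}
\item[(1)] (\cite{BDKM}) For each $k\geq3$, there are only finitely many such graphs $\Gamma$.
\item[(2)] (\cite{BK}) $\Gamma$ is $k$-connected.
\item[(3)] (\cite{HK}) $D\leq k^3h$.
\item[(4)] (\cite{PyberDiam}) $D\leq5\log_2n$.
\end{itemize}
\end{theorem}

\begin{theorem}(\cite[Result 2.1]{Metsch})\label{metsch}
Let $s$ be a positive integer with
\[(s+1)(a_1+1)-k>(c_2-1)\binom{s+1}{2}\quad\mbox{and}\quad a_1+1>(c_2-1)(2s-1).\]
Call a maximal clique {\em grand} if it has at least $a_1+2-(c_2-1)(s-1)$ vertices. Then every edge lies in exactly one grand clique, and every vertex lies in at most $s$ of them. In particular, $\Gamma$ has no $(s+1)$-claws.
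\end{theorem}

\begin{theorem}(\cite{FKK})\label{fkk}
Suppose that, for every partition of the vertex set of a hypergraph into $m$ classes, at least $2(m-1)$ hyperedges meet more than one class. Then one can choose at most one pair of vertices from each hyperedge so that the chosen pairs, counted with multiplicity, decompose into two spanning trees.
\end{theorem}

A bipartite graph with two parts of size $m$ is a {\it bipartite $C$-expander} if every subset $U$ of a part with $|U|\leq m/(2C)$ has at least $C|U|$ neighbours, and there is an edge between any two subsets of different parts of size at least $m/(2C)$.

\begin{theorem}\label{expander}
For a sufficiently large constant $C$, the following holds.
\begin{itemize}
\item[(1)] (\cite{DMMPS}) A connected regular graph of valency $k\geq 3$ is Hamiltonian if all its eigenvalues other than $k$ have absolute value at most $k/C$.
\item[(2)] (\cite{DKLMPS}; see Definition 3.1 and the appendix there) In a sufficiently large bipartite $C$-expander, any two vertices in different parts are the ends of a Hamilton path.
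\end{itemize}
\end{theorem}

The next lemma uses the path arguments of \cite{DSC,DS}. For distance-regular graphs, a spectral gap of order $D^{-2}$ was obtained in \cite{PS}.

\begin{lemma}\label{gap}
\begin{itemize}
\item[(1)] Every eigenvalue $\theta\neq\pm k$ satisfies $|\theta|\leq\left(1-\frac1{5D^2}\right)k$.
\item[(2)] If $1\leq r\leq D$, then for every vertex $x$ and every $t\geq0$,
\[\left\|\left(\tfrac{I+P}2\right)^t\one_x\right\|_2^2\leq(D+1)2^{-r/5}+e^{-t/(2r^2)}.\]
\end{itemize}
\end{lemma}
\pf In a uniformly random geodesic of length $i$, every arc is uniformly distributed, and the ends form a uniformly random pair at distance $i$. The Cauchy--Schwarz inequality therefore gives $\langle f,(I-A_i/k_i)f\rangle\leq i^2\langle f,(I-P)f\rangle$ for all $f$. Put $n_r=k_0+\cdots+k_r$ and $B_r=(A_0+\cdots+A_r)/n_r$. By averaging,
\begin{equation}\label{poincare}
\langle f,(I-B_r)f\rangle\leq r^2\langle f,(I-P)f\rangle.
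\end{equation}

(1) Taking $r=D$ shows that $\theta\leq(1-D^{-2})k$. If $\Gamma$ is bipartite, then its spectrum is symmetric and we are done. Otherwise, take a uniformly random closed walk $x_0\ldots x_j$ of some odd length $j\leq2D+1$. Its arcs are uniformly distributed, and $2f(x_0)=\sum_{i<j}(-1)^i(f(x_i)+f(x_{i+1}))$. Hence $2\|f\|_2^2\leq j^2\langle f,(I+P)f\rangle$, and so $1+\theta/k\geq2/j^2\geq1/(5D^2)$.

(2) Let $k_j$ be the largest $k_i$. By Theorem \ref{known} (4), $k_j\geq2^{D/5}/(D+1)$. If $j\leq r$, then $n_r\geq k_j$. If $j>r$, then $k_r\geq k_j^{r/j}\geq k_j^{r/D}$ by log-concavity. In both cases $n_r\geq2^{r/5}/(D+1)$.

Let $f$ be a probability vector and $f'=\frac12(I+P)f$. Then $\langle f,B_rf\rangle\leq1/n_r$ and $\|f'\|_2^2\leq\langle f,f'\rangle$. So Eq. (\ref{poincare}) gives
\[\|f'\|_2^2-\frac1{n_r}\leq\Big(1-\frac1{2r^2}\Big)\Big(\|f\|_2^2-\frac1{n_r}\Big),\]
and (2) follows by iteration.\epf

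\subsection{Some structure theory for distance-regular graphs with $c_2=1$}

Suppose that $c_2=1$. Then every edge lies in a unique maximal clique, its {\it line}, which has $a_1+2$ vertices. A walk is {\it straight} if consecutive edges lie on different lines. Thus geodesics are straight, and a straight walk of positive length has exactly $b_1$ straight extensions by one vertex. Put $\mathsf g=2h+2$ if $c_{h+1}\geq2$, and $\mathsf g=2h+3$ otherwise. A {\it polygon} is a closed walk $v_0v_1\ldots v_{\mathsf g}$ that is straight, also at $v_0=v_{\mathsf g}$.

\begin{lemma}\label{straight}
If $c_2=1$, then the following holds.
\begin{itemize}
\item[(1)] Every straight walk of length at most $h+1$ is a geodesic.
\item[(2)] Let $v_0\ldots v_{h+1}$ be straight. Then the $a_1$ other vertices of the line $v_hv_{h+1}$ lie in $\Gamma_{h+1}(v_0)$, and some straight extension ends in $\Gamma_h(v_0)\cup\Gamma_{h+1}(v_0)$.
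\item[(3)] All straight $(h+1)$-walks are initial segments of the same positive number of polygons.
\end{itemize}
\end{lemma}
\pf (1) A geodesic of length $i$, where $1\leq i\leq h$, has $b_i=b_1$ geodesic extensions. So these are all of its straight extensions.

(2) The first statement follows from (1). If the second failed, then $(c_{h+1},a_{h+1},b_{h+1})=(1,a_1,b_1)$, contrary to the definition of $h$.

(3) Fix a straight walk $v_0\ldots v_{h+1}$. Suppose that $c_{h+1}\geq2$. By (1), a polygon must return to $v_0$ along one of the $c_{h+1}-1$ other geodesics. Geodesics of length $h$ are unique, so each of these leaves $v_{h+1}$ through a vertex of $\Gamma_h(v_0)\setminus\{v_h\}$. By (2), the closed walk is straight at $v_{h+1}$, and by symmetry at $v_0$. So there are $c_{h+1}-1$ polygons.

Suppose that $c_{h+1}=1$. By (1), a polygon must continue to a vertex $v_{h+2}\in\Gamma_{h+1}(v_0)$ off the line $v_hv_{h+1}$, and then follow the unique geodesic to $v_0$. By (2), there are $a_{h+1}-a_1>0$ choices, and we check that each gives a polygon. If $v_{h+3}$ were on the line $v_{h+1}v_{h+2}$, then $c_{h+1}=1$ would force $v_{h+3}=v_h$, contrary to the choice of $v_{h+2}$. So $v_{h+1}\ldots v_{\mathsf g-1}$ is straight, and hence is a geodesic of length $h+1$. As $d(v_{h+1},v_1)=h$, we have $v_1\neq v_{\mathsf g-1}$. Also $v_1\sim v_{\mathsf g-1}$ would force $v_1=v_{\mathsf g-2}\in\Gamma_2(v_0)$, which is absurd. So the walk is straight at $v_0$.\epf

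\section{Distance-regular graphs without large claws}\label{sect-claws}

In this section we deal with case (C).

\begin{theorem}\label{thmC}
If $(a_1+1)^2\geq8kc_2$, then $\Gamma$ is Hamiltonian.
\end{theorem}
\pf Put $s=\lfloor2k/(a_1+1)\rfloor\geq2$. Then $k\geq a_1+1\geq4sc_2$ and
\[(s+1)(a_1+1)-k>\tfrac12(s+1)(a_1+1)\geq2s(s+1)c_2.\]
So Theorem \ref{metsch} applies, and every grand clique has at least $3s$ vertices. Consider the hypergraph on the set of grand cliques that has, for each $x\in V(\Gamma)$, a hyperedge $H_x$ consisting of the grand cliques through $x$.

Partition the grand cliques into $m\geq2$ classes, and fix a class $\mathcal K$. Let $Z$ be the set of vertices $x$ such that $H_x$ meets both $\mathcal K$ and its complement. Suppose that $|Z|<2s$. Then every grand clique has a vertex outside $Z$. So $V(\Gamma)\setminus Z$ splits into two non-empty sets, according as $H_x\subseteq\mathcal K$ or $H_x\cap\mathcal K=\emptyset$, and no edge joins them. This contradicts Theorem \ref{known} (2). Hence $|Z|\geq2s$. As $|H_x|\leq s$, at least $2m$ hyperedges meet more than one class.

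Take the two spanning trees given by Theorem \ref{fkk}. Add to the first tree a set of edges of the second so that all degrees become even, and take an Euler tour of the result. This gives a cyclic sequence of distinct vertices of $\Gamma$, in which each consecutive pair is assigned a grand clique containing it, and every grand clique is assigned at least once. Insert every remaining vertex $x$ between a pair that is assigned a member of $H_x$. This yields a Hamilton cycle.\epf

\section{Distance-regular graphs with a long head}\label{sect-long}

In this section we show that the graphs in case (L) are strong expanders. Here $c_2=1$ and $a_1<\sqrt{8k}$.

\begin{theorem}\label{thmL}
Let $0<\varepsilon<1$. If $\Gamma$ satisfies (L) and $k$ is sufficiently large in terms of $\varepsilon$, then every eigenvalue $\theta\neq\pm k$ satisfies $|\theta|<\varepsilon k$.
\end{theorem}
\pf Suppose that $\varepsilon k\leq|\theta|<k$. Define $\tau_0=1$, $\tau_1=\theta/k$ and
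\[\tau_{j-1}+a_1\tau_j+b_1\tau_{j+1}=\theta\tau_j\qquad(j\geq1).\]
By Eq. (\ref{rec}), $u_j=\tau_j$ for $j\leq h+1$. Put $\gamma=1/(5D^2)$ and $\Delta=\gamma(\varepsilon/2)^{h+1}$.

\begin{claim}\label{ratio}
We have $|\tau_h-\tau_{h+2}|\geq\Delta$ and $|\tau_{h+1}-\tau_{h+2}|\geq\Delta$.
\end{claim}
\noindent{\em Proof of Claim \ref{ratio}: }
The ratios $\rho_j=\tau_{j+1}/\tau_j$ satisfy $\rho_0=\theta/k$ and $b_1\rho_j=\theta-a_1-1/\rho_{j-1}$. If $|\rho_{j-1}|\geq\varepsilon/2$, then
\[|\rho_j-\theta/k|\leq(2a_1+1+2/\varepsilon)/b_1\leq\varepsilon/4.\]
By induction, this holds for all $j$. So $\rho_j$ has the sign of $\theta$, and $|\rho_j|\geq\varepsilon/2$. It remains to show that $|\rho_j|\leq1-\gamma$.

If $\theta>0$, then inductively $\rho_j\leq(\theta-a_1-1)/b_1\leq\theta/k$, and Lemma \ref{gap} (1) applies. If $\theta<0$ and $a_1=0$, then the same argument applies to $|\rho_j|$ and $|\theta|$. If $\theta<0$ and $a_1>0$, then the Gram matrix of a triangle gives $|\theta|\leq k/2$, so that $|\rho_j|\leq3/4$.\epf

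Put $r=\lfloor(h+1)/2\rfloor$, and fix a straight walk of length $h+2-r$ starting at a vertex $x$. It has $b_1^{r-1}$ extensions $\sigma$ to a straight $(h+1)$-walk. Let $Y_\sigma$ be the set of the $b_1$ vertices that extend $\sigma$ to a straight walk. By Lemma \ref{straight} (2) and Eq. (\ref{rec}),
\[\sum_{y\in Y_\sigma}\langle\hat x,\hat y\rangle=\theta\tau_{h+1}-\tau_h-a_1\tau_{h+1}=b_1\tau_{h+2},\]
and one of the $b_1$ terms equals $\tau_h$ or $\tau_{h+1}$. By Claim \ref{ratio}, there are $y,y'\in Y_\sigma$ such that $z_\sigma=\hat y-\hat y'$ satisfies $|\langle\hat x,z_\sigma\rangle|\geq\Delta$.

We show that the vectors $z_\sigma$ are pairwise orthogonal. Let $\sigma\neq\sigma'$, $y\in Y_\sigma$ and $y'\in Y_{\sigma'}$. Walk from $y$ back along $\sigma$ to the vertex where $\sigma$ and $\sigma'$ separate, and then along $\sigma'$ to $y'$. Skip that vertex if the two edges at it lie on one line. This walk is straight, and its length is at most $2r\leq h+1$. By Lemma \ref{straight} (1), $d(y,y')$ does not depend on the choice of $y$ and $y'$. Hence $\langle z_\sigma,z_{\sigma'}\rangle=0$.

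As $\|z_\sigma\|_2\leq2$, Bessel's inequality gives $b_1^{r-1}\Delta^2\leq4$. Using $b_1\geq k/2$ and Theorem \ref{known} (3), we find
\[(k/2)^{h/2-1}(\varepsilon/2)^{2h+2}\leq100D^4\leq100k^{12}h^4.\]
So $k^{h/2-13}\leq K^h$, where $K$ depends only on $\varepsilon$. Since $h\geq30$, we have $h/2-13\geq h/15$. Thus $k\leq K^{15}$, a contradiction.\epf

\begin{cor}\label{corL}
If $\Gamma$ satisfies (L) and $k$ is sufficiently large, then $\Gamma$ is Hamiltonian.
\end{cor}
\pf Let $C$ be as in Theorem \ref{expander}, and apply Theorem \ref{thmL} with $\varepsilon=1/(3C)$. If $\Gamma$ is not bipartite, use Theorem \ref{expander} (1). Otherwise, by the expander mixing lemma, the number of edges between subsets $U,U'$ of different parts differs from $2k|U||U'|/n$ by at most $\varepsilon k\sqrt{|U||U'|}$. It is therefore positive if $|U|,|U'|\geq n/(4C)$, and it is less than $k|U|$ if $|U|\leq n/(4C)$ and $|U'|<C|U|$. So $\Gamma$ is a bipartite $C$-expander, and we apply Theorem \ref{expander} (2) to two adjacent vertices.\epf

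\section{Distance-regular graphs with a short head}\label{sect-short}

In this section we prove the following result.

\begin{theorem}\label{thmS}
If $\Gamma$ satisfies (S) and $k$ is sufficiently large, then $\Gamma$ is Hamiltonian.
\end{theorem}

Throughout the section, $\Gamma$ satisfies (S), $k$ is large, and the constants in $O(\cdot)$ and $\Omega(\cdot)$ do not depend on $\Gamma$. By Theorem \ref{known} (3), we have $D\leq k^4$ and $\log n\leq k^5$. Put
\[\ell=\lceil\log k\rceil,\qquad t=\ell^6,\qquad\omega=\ell^8.\]

\subsection{Detours}\label{sub-detours}

A random set of $O(1)$ vertices is {\it spread} if it contains any given vertex with probability $O(k^{-1/2})$. A randomly chosen walk of length $O(1)$ is {\it flat} if it uses any given edge with probability $O(1/(nk))$. The {\it interior} of a walk $v_0\ldots v_j$ is $\{v_1,\ldots,v_{j-1}\}$. The walk is {\it consistent} if no vertex occurs at two interior positions of different parity.

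\begin{lemma}\label{bypass}
To each $2$-walk $xwy$ one can assign a random consistent walk from $x$ to $y$, of even length $O(1)$ and with non-empty spread interior, so that this walk is flat when $xwy$ is chosen uniformly at random.
\end{lemma}
\pf Call a $2$-walk $xwz$ {\it admissible} if $d(x,z)=2$, or if $x\sim z$ and $a_1,c_2\geq2$. By (S), every arc extends to the same number $k-O(\sqrt k)$ of admissible $2$-walks. For each admissible $xwz$, we define a random walk $\Pi(x,w,z)$ from $z$ to $x$, of a fixed length $O(1)$, such that:
\begin{itemize}
\item[(a)] if $xw$ is fixed and $z$ is uniformly random, then the vertices before the last one form a spread set;
\item[(b)] if $xwz$ is a uniformly random admissible $2$-walk, then $\Pi(x,w,z)$ is flat.
\end{itemize}

Suppose that $c_2\geq2$. Let $\Pi(x,w,z)=zmx$, where $m$ is a uniformly random common neighbour of $x$ and $z$ other than $w$. If $xwz$ is a uniformly random admissible $2$-walk, then so is $xmz$, which gives (b). For (a), fix a vertex $m\neq w$. It is adjacent to at most $\max\{a_1,c_2\}$ neighbours $z$ of $w$. Those with $z\not\sim x$ contribute $O(\max\{a_1,c_2\}/(kc_2))$ to the probability of choosing $m$, and this is $O(k^{-1/2})$ by (S). There are at most $a_1$ admissible $z\sim x$, and together they contribute $O(1/k)$.

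Suppose that $c_2=1$. Choose a uniformly random polygon with $v_0v_1v_2=xwz$, and let $\Pi(x,w,z)=v_2\ldots v_{\mathsf g}$. By Lemma \ref{straight} (3), the polygon in (b) is uniformly distributed, and hence so is each of its arcs. In (a), both $v_0v_1\ldots v_{h+1}$ and $v_1v_0v_{\mathsf g-1}\ldots v_{\mathsf g-h}$ are uniformly random straight extensions of their first arcs. So each of their new vertices takes a given value with probability at most $1/b_1$. The only position left is $v_{h+2}$ when $c_{h+1}=1$. This vertex determines the geodesic $v_1\ldots v_{h+2}$, and hence $v_2$, so the same bound holds.

Given $xwy$, choose $z$ uniformly among the $k-O(\sqrt k)$ vertices for which both $xwz$ and $ywz$ are admissible. Follow $\Pi(x,w,z)$ backwards and then $\Pi(y,w,z)$. By (a) and (b), only consistency remains to be checked. It is clear if $c_2\geq2$. If $c_2=1$, then distances on a polygon are distances in $\Gamma$ by Lemma \ref{straight} (1). So the position of a vertex on either half is determined by its distances from $w$ and $z$, and a repeated vertex occurs at two positions symmetric about $z$.\epf

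\begin{cor}\label{detour}
\begin{itemize}
\item[(1)] To each $3$-walk $xuvy$ one can assign a random walk from $x$ to $y$ of odd length $O(1)$, called its {\em detour}, which has spread interior and is consistent with probability at least $1/2$. The detour of a uniformly random $3$-walk is flat.
\item[(2)] To each vertex $x$ one can assign a random cycle $C(x)$ through $x$, of even length $O(1)$, whose other vertices form a spread set. If $x$ is uniformly random, then $C(x)$ is flat.
\end{itemize}
\end{cor}
\pf (1) Apply Lemma \ref{bypass} to $xuv$, obtaining a walk $x\ldots mv$. In $x\ldots mvy$, replace $mvy$ by the walk that Lemma \ref{bypass} assigns to it. Given the first walk, the interior of the second is spread. So the two interiors are disjoint with probability $1-o(1)$, and then the result is consistent. If $xuvy$ is uniformly random, then $mvy$ equals any given $2$-walk with probability $O(1/(nk^2))$. So the result is flat.

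(2) Choose neighbours $y,y'$ of $x$ independently and uniformly, and apply Lemma \ref{bypass} to $yxy'$. Condition on the event, of probability $1-o(1)$, that $y\neq y'$ and the interior avoids $x,y,y'$. By consistency, erasing loops leaves a path of even length from $y$ to $y'$. Close it up through $x$.\epf

\subsection{Correcting weights}\label{sub-weights}

Let $\GG$ be the bipartite double of $\Gamma$. It has vertices $x^+$ and $x^-$ for $x\in V(\Gamma)$, and an edge $u^+v^-$ for each arc $uv$. We identify this edge with the arc. A {\it weighting} is a real function $\varphi$ on the edges of $\GG$. For a vertex $a$ of $\GG$, let $\partial\varphi(a)$ be the sum of $\varphi$ over the edges at $a$.

We first show that a locally determined random weighting can be replaced by a uniformly small one with the same vertex sums, provided that its mean and its vertex sums are small.

\begin{lemma}\label{smooth}
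Consider finitely many independent random variables. For each $x\in V(\Gamma)$, let $I(x)$ be a set of at most $k^{O(1)}$ of them, such that each variable lies in at most $k^{O(1)}$ of these sets. Let $\zeta$ be a random weighting with $\|\zeta\|\leq k^{O(1)}$, and let $\mathcal E_x$ be events of probability at most $e^{-\Omega(\omega)}$. Suppose that $I(x)$ determines $\mathcal E_x$ and the values of $\zeta$ on all arcs at $x$. Then there are an outcome in which no $\mathcal E_x$ occurs and a weighting $\varphi$ such that, for this outcome,
\[\partial\varphi=\partial\zeta\quad\mbox{and}\quad k\|\varphi\|\leq t\|\partial\zeta\|+(t+1)k\|\E\zeta\|+1/k.\]
\end{lemma}
\pf Let $\widetilde A$ be the adjacency matrix of $\GG$, and put $Q=\frac12(I-\widetilde A/k)$. This matrix does not increase the maximum norm. Its fixed space $\mathcal N$ consists of the functions $f$ with $f(u^+)+f(v^-)=0$ on all edges, so the image of $\partial$ lies in $\mathcal N^\perp$. By Lemma \ref{gap} (1), the eigenvalues of $Q$ on $\mathcal N^\perp$ lie in $[0,1-1/(10D^2)]$.

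For a vertex $a$ of $\GG$, let $q_a$ be the projection of $Q^t\one_a$ onto $\mathcal N^\perp$. We claim that
\begin{equation}\label{heat}
\|q_a\|_2\leq e^{-\Omega(\ell^2)}.
\end{equation}
If $D\leq\ell^2$, this follows from the bound on the eigenvalues. Otherwise, note that the absolute values of the entries of $Q^t\one_a$ form the distribution of the lazy random walk on $\GG$, which projects to the lazy random walk on $\Gamma$. So Eq. (\ref{heat}) follows from Lemma \ref{gap} (2) with $r=\ell^2$.

Put $g=\partial(\zeta-\E\zeta)\in\mathcal N^\perp$. Then $(Q^tg)(a)=\langle q_a,g\rangle$ has mean zero. Each variable affects at most $k^{O(1)}$ entries of $g$, each by at most $k^{O(1)}$, and each entry is affected by at most $k^{O(1)}$ variables. By the Cauchy--Schwarz inequality, McDiarmid's inequality applies with $\sum_je_j^2\leq k^{O(1)}\|q_a\|_2^2\leq k^{-31}$. Hence the event $\mathcal F_a$ that $|(Q^tg)(a)|>k^{-15}$ has probability at most $2e^{-2k}$.

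For $a=x^\pm$, the event $\mathcal F_a$ is determined by the sets $I(y)$ with $d(x,y)\leq t$. So each of the events $\mathcal E_x,\mathcal F_a$ shares variables with at most $k^{2t+O(1)}=e^{O(\ell^7)}$ of them. By the local lemma, there is an outcome in which none occurs.

For this outcome put $f=\sum_{j\geq0}Q^jg$. Then
\[\|f\|\leq t\|g\|+\|Q^tg\|\sum_{j\geq0}\min\{1,\sqrt n\,e^{-j/(10D^2)}\}\leq t\|g\|+1/k,\]
since the last sum is $O(D^2\log n)=O(k^{13})$. The weighting $\varphi'(uv)=(f(u^+)+f(v^-))/(2k)$ satisfies $\partial\varphi'=(I-Q)f=g$. As $\|g\|\leq\|\partial\zeta\|+k\|\E\zeta\|$, we may take $\varphi=\E\zeta+\varphi'$.\epf

Next we move a weighting into a prescribed subgraph. We lift a detour from $x$ to $y$ to the walk from $x^-$ to $y^+$ in $\GG$. A set $W\subseteq V(\GG)$ is {\it $\beta$-rich} if every vertex of $\GG$ has at least $\beta k$ neighbours in $W$, and the lifted detour of every $3$-walk has its interior in $W$ with probability at least $\beta$.

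\begin{lemma}\label{reroute}
If $W$ is $\beta$-rich and $\partial\varphi$ vanishes outside $W$, then there is a weighting $\psi$, supported on the edges inside $W$, with $\partial\psi=\partial\varphi$ and $\|\psi\|=O(\beta^{-3}\|\varphi\|)$.
\end{lemma}
\pf Let $\sigma_a$ be the uniform distribution on the edges from $a$ to $W$, and let $\nu_a$ be that on their other ends. Then $\partial\sigma_a=\one_a+\nu_a$. For an edge $e=u^+v^-$, choose $x^-$ and $y^+$ independently according to $\nu_{u^+}$ and $\nu_{v^-}$. Take the lifted detour of $xuvy$, conditioned to lie in $W$, and let $\chi_e$ be the expectation of the alternating sum of its edges. The length is odd, so $\partial\chi_e=\nu_{u^+}+\nu_{v^-}$. Therefore
\[\psi=\sum_a\partial\varphi(a)\,\sigma_a-\sum_e\varphi(e)\,\chi_e\]
is supported inside $W$ and satisfies $\partial\psi=\partial\varphi$. The first sum has norm at most $2\|\varphi\|/\beta$. In the second, restricting $x^-$, $y^+$ and the detour to $W$ multiplies probabilities by at most $\beta^{-3}$. There are $nk$ edges $e$, so flatness gives $\sum_e|\chi_e(e')|=O(\beta^{-3})$ for every edge $e'$.\epf

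\subsection{An absorbing cycle}\label{sub-spine}

The main result of this subsection is the following. Directed cycles of length $2$ are allowed in (1).

\begin{prop}\label{spine}
There are a cycle $S$ in $\Gamma$ and a set of vertex-disjoint arcs outside $S$, called {\em ports}, with the following properties. Let $X$ be the set of heads of the ports, $Y$ the set of their tails, and $B=V(\Gamma)\setminus(V(S)\cup X\cup Y)$. Put $W_0=X^+\cup Y^-$ and $W=W_0\cup B^+\cup B^-$.
\begin{itemize}
\item[(1)] If $V(\Gamma)\setminus V(S)$ can be partitioned into directed cycles, each containing a port, then $\Gamma$ is Hamiltonian.
\item[(2)] $W_0$ is $\beta$-rich for some $\beta\geq\omega^{-O(1)}$.
\item[(3)] There is a weighting $\mu$ with $\partial\mu=\one_W$ that takes values in $[\frac1{2k},\frac2k]$ on the edges inside $W$ and vanishes elsewhere.
\end{itemize}
\end{prop}
\pf Put $p=\omega^{-6}$ and $N=k^7$. We shall construct $S$ along a closed walk that uses all arcs about equally often on average. To limit the dependence between its pieces, we first fix a supply of geodesics.

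\begin{claim}\label{supply}
There are an even integer $m$, vertices $v_{i,a}$, and geodesics $\gamma(i,a,b)$ from $v_{i,a}$ to $v_{i+1,b}$, for $i\in\mathbb Z_m$ and $a,b\in\mathbb Z_N$, such that every arc lies on $(1+o(1))pN^2/k$ of these geodesics, and every vertex lies on at most $N^2$ of them.
\end{claim}
\noindent{\em Proof of Claim \ref{supply}: }
Let $\bar d$ be the mean distance between two independent uniformly random vertices. As $\frac12\leq\bar d\leq5\log_2n$, there is an even $m$ with $m\bar d=(1+o(1))pn$. Choose the vertices, and then the geodesics, independently and uniformly. A given arc lies on $\gamma(i,a,b)$ with probability $\bar d/(nk)$, and a given vertex with probability $(\bar d+1)/n$. Divide the geodesics into $2N$ classes according to $b-a$ and the parity of $i$. Within a class they are independent, and the expected number through an arc or a vertex is at least $pN/(3k)$. By Chernoff's bound, such a number has relative error more than $1/\omega$ with probability at most $\exp(-k^6/\omega^{O(1)})$. As $\log n\leq k^5$, a union bound proves the claim.\epf

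The construction has four stages. We call a position on a closed walk a {\it visit}, and the arc from a visit to the next one a {\it step}.

\smallskip\noindent{\it Stage 1.} Choose $\xi_i\in\mathbb Z_N$ independently and uniformly. Let $T_0$ be the closed walk formed by the geodesics $\gamma(i,\xi_i,\xi_{i+1})$. Call a vertex {\it good} if $T_0$ makes at least $pk/2$ visits to its neighbours.

\smallskip\noindent{\it Stage 2.} Independently, each vertex receives the sign $+$ with probability $p$, the sign $-$ with probability $p$, and otherwise no sign. Each signed vertex $x$ draws $\omega$ independent copies of $C(x)$. It selects one, $C_x$, whose vertices other than $x$ lie on no cycle drawn by another vertex. Write the vertices of $C_x$ in cyclic order as $x,x',y_1,\ldots,y_{2q}$. The port of $x$ is $x'x$ if its sign is $+$, and $xx'$ if its sign is $-$.

Each good signed vertex $x$ also chooses uniformly a visit of $T_0$ to a neighbour of $x$, say to $w$. There we insert an {\it excursion} $wx\ldots xw$ of length $O(1)$, whose middle part moves along edges of $C_x$. We choose it, by a fixed rule, so that its steps include the $q$ arcs
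\begin{equation}\label{marked}
y_1y_2,\quad y_{2q}y_{2q-1},\quad y_3y_4,\quad y_{2q-2}y_{2q-3},\quad\ldots
\end{equation}
in this order, and we {\it mark} these $q$ steps. Excursions at the same visit are made one after another, following a fixed order of $V(\Gamma)$. Let $T$ be the resulting closed walk.

\smallskip\noindent{\it Stage 3.} Each visit of $T$ draws $\omega$ neighbours of its vertex, independently and uniformly. It selects one, its {\it anchor}, that lies on no $C_x$ and was drawn by no other visit.

\smallskip\noindent{\it Stage 4.} Each unmarked step $uv$ of $T$, with anchors $z$ and $z'$, draws $\omega$ independent detours of $zuvz'$. It selects one whose interior avoids all cycles $C_x$, all anchors, and all detours drawn by other steps.

\smallskip
In Stages 2--4, if no draw is suitable, then the first draw is selected. We then say that a {\it failure} occurs at the vertex concerned (for a step, at its first vertex).

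Replace each marked step $uv$, with anchors $z$ and $z'$, by $zuvz'$. Replace each unmarked step by its selected detour with loops erased. This gives a closed walk $S$. Let $Z$ consist of the arcs of $S$ and the ports. If all vertices are good and there are no failures, then $S$ is a cycle, and the ports are disjoint from $S$ and from each other.

We next show that the draws are locally sparse. A {\it test function} on $j$-walks is a non-negative function $f$, supported on the walks in some ball of radius $O(1)$, with $\|f\|=O(k^{-1/2})$ and $\sum f=O(k^j)$. Let $\alpha\geq p$. A random multiset $\mathcal A$ of $j$-walks is {\it $\alpha$-light} if:
\begin{itemize}
\item each $j$-walk has expected multiplicity $O(\alpha k^{-j})$;
\item for each test function $f$, the sum $f(\mathcal A)=\sum_{a\in\mathcal A}f(a)$ is $O(\alpha)$, except with probability $e^{-\Omega(k^{1/4})}$.
\end{itemize}
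The constants in the second condition may depend on those for $f$.

\begin{claim}\label{light}
Take all cycles and detours that are drawn, and all walks $zuvz'$ where $uv$ is a step of $T$ and $z,z'$ are drawn by its two visits. The multiset of their arcs, in both directions, is $\omega^{-2}$-light. So is the multiset $U$ of their vertices.
\end{claim}
\noindent{\em Proof of Claim \ref{light}: }
Lightness is preserved by reversal, by taking submultisets, and by unions of $O(1)$ multisets. It also passes from one stage to the next, as follows. Let $\mathcal A$ be an $\alpha$-light multiset of $j$-walks, and let each $a\in\mathcal A$ produce at most $\omega^{O(1)}$ walks of length $j'$. Suppose that, given the past, the members of $\mathcal A$ fall into $O(1)$ classes within which they act independently, and $a$ produces $b$ at most $\lambda K(a,b)$ times on average. Here $\lambda\geq1$, and $K$ is a fixed non-negative function that vanishes unless $a$ and $b$ are within distance $O(1)$ and satisfies
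\begin{equation}\label{kernel}
\sum_bK(a,b)=O(1),\qquad\sum_aK(a,b)=O(k^{j-j'}).
\end{equation}
Then the multiset $\mathcal B$ of the walks produced is $\lambda\alpha$-light. Indeed, the bound on multiplicities is immediate. If $f$ is a test function, then so is $Kf$, and the conditional mean of $f(\mathcal B)$ is at most $\lambda(Kf)(\mathcal A)$. Each $a$ contributes at most $\omega^{O(1)}k^{-1/2}$, so Chernoff's bound applies to each class.

Each arc has expected multiplicity $(1+o(1))p/k$ in $T_0$. A geodesic has $O(1)$ steps in a ball of radius $O(1)$, and the geodesics with $i$ of a given parity are independent. By Chernoff's bound, the steps of $T_0$ are $p$-light. The signed vertices are $p$-light as well. So the arcs of the drawn cycles are $\omega p$-light, where Eq. (\ref{kernel}) holds by flatness.

Given $T_0$, the first arcs $wx$ of the excursions are independent for different $x$. Each visit to $w$ produces $wx$ with probability at most $2p/(pk/2)=4/k$. The argument above, with Chernoff's bound applied to the sum over $x$, shows that these arcs are $p$-light. Hence the steps of $T$ are $\omega p$-light.

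Each step of $T$ produces $\omega^2$ walks $zuvz'$, each with uniformly random ends. The steps fall into three classes within which they share no visits. So these $3$-walks are $\omega^3p$-light, and so are their arcs. By flatness, the arcs of the drawn detours are $\omega^4p$-light, and $\omega^4p=\omega^{-2}$. Finally, let each arc produce its two ends.\epf

Let $\mathcal R_x$ be the following family of at most $k^{O(1)}$ spread random sets: a uniformly random neighbour of $x$, the set $V(C(x))\setminus\{x\}$, and the interiors of the detours of the $3$-walks through $x$. For $R\in\mathcal R_x$, the function $f_R(v)=\Pr(v\in R)$ is a test function on vertices. By Claim \ref{light}, there is a constant $K_1$ such that, except with probability $e^{-\Omega(k^{1/4})}$,
\begin{equation}\label{sparse}
f_R(U)\leq K_1\omega^{-2}\qquad\mbox{for all }R\in\mathcal R_x.
\end{equation}

Let $\Lambda\subseteq W_0$ consist of the vertices $x^+$ with $x$ of sign $+$ and the vertices $x^-$ with $x$ of sign $-$. Put $\beta=p^{K_2}/4$, where the constant $K_2$ bounds the length of a detour. Let $\mathcal E_x$ be the event that one of the following happens.
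\begin{itemize}
\item[(i)] The vertex $x$ is not good.
\item[(ii)] A failure occurs at $x$.
\item[(iii)] For some $R\in\mathcal R_x$, the sum of $f_R$ over the set of vertices of $\Gamma$ that lie on arcs of $Z$ exceeds $K_1\omega^{-2}$.
\item[(iv)] The vertex $x$ has fewer than $pk/2$ neighbours of some sign, or the lifted detour of some $3$-walk starting at $x$ has its interior in $\Lambda$ with probability less than $\beta$.
\end{itemize}

\begin{claim}\label{rare}
We have $\Pr(\mathcal E_x)\leq e^{-\Omega(\omega)}$.
\end{claim}
\noindent{\em Proof of Claim \ref{rare}: }
(i) The expected number of visits of $T_0$ to $\Gamma_1(x)$ is $(1+o(1))pk$, and each geodesic makes at most three. Apply Chernoff's bound to even and odd $i$ separately.

(ii) At most $k^{O(1)}$ selections are made at $x$. Consider one of them, and condition on everything that precedes its draws and on all other draws of its stage. Its $\omega$ draws give independent copies of some $R\in\mathcal R_x$, one of which has to avoid a known subset $F$ of $U$. If $f_R(F)\leq1/2$, then it fails with probability at most $2^{-\omega}$. If $f_R(F)>1/2$, then Eq. (\ref{sparse}) is violated.

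(iii) This also violates Eq. (\ref{sparse}).

(iv) The first part follows from Chernoff's bound. In the second, regard the probability in question as a function of the signs. A detour is consistent with probability at least $1/2$, so this function has mean at least $2\beta$. Changing the sign of $v$ changes it by at most $f_R(v)$, where $R$ is the interior of the detour. As $\sum_vf_R(v)^2=O(k^{-1/2})$, McDiarmid's inequality and a union bound over the $k^3$ walks complete the proof.\epf

Call a vertex of $\GG$ {\it covered} if it lies on an edge of $Z$. For every outcome of the construction, define
\[\zeta(e)=\tfrac1k\,\one[e\mbox{ has a covered end}]-\one[e\in Z].\]
By Claim \ref{light}, $\Pr(e\in Z)=O(\omega^{-2}/k)$ for all $e$. Hence $k\|\E\zeta\|=O(\omega^{-2})$.

We check the locality required in Lemma \ref{smooth}. The independent variables are the $\xi_i$, together with one random seed for each vertex $x$. The seed supplies the sign of $x$ and all draws and choices made by $x$ and by the visits and steps at $x$, these being ordered by the index $i$ and then by position. Each stage only inspects a ball of bounded radius. So we may let $I(x)$ consist of the seeds within distance $O(1)$ of $x$, and of those $\xi_i$ for which some $\gamma(i-1,a,b)$ or $\gamma(i,a,b)$ comes within distance $O(1)$ of $x$. By Claim \ref{supply}, $|I(x)|\leq k^{O(1)}$. As $N,D\leq k^{O(1)}$, each variable lies in at most $k^{O(1)}$ of these sets.

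Fix an outcome and a weighting $\varphi$ as in Lemma \ref{smooth}. Since (i) and (ii) never happen, $S$ is a cycle, $Z$ is a matching of $\GG$, and $W$ is the set of uncovered vertices. Since (iv) never happens, (2) holds.

We prove (3). The function $\partial\zeta$ vanishes at covered vertices. At a vertex of $W$, it equals the proportion of covered neighbours. Since (iii) never happens, $\|\partial\zeta\|=O(\omega^{-2})$ and $W$ is $\frac12$-rich. Thus $k\|\varphi\|=o(1)$. Lemma \ref{reroute} gives a weighting $\psi$ inside $W$ with $\partial\psi=\partial\zeta$ and $k\|\psi\|=o(1)$. We take $\mu=\frac1k+\psi$ on the edges inside $W$.

It remains to prove (1). Let $C$ be one of the given cycles, and choose a signed vertex $x$ whose port lies on $C$. Read the indices of $y_1,\ldots,y_{2q}\in C_x$ modulo $2q$. By Eq. (\ref{marked}), the excursion of $x$ yields a subpath of $S$ from $y_1$ to $y_{q+1}$. This subpath consists of the $q$ edges $y_{2j-1}y_{2j}$, and of paths joining $y_{1+j}$ and $y_{1-j}$ for $1\leq j\leq q-1$.

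The reflection $i\mapsto2-i$ fixes $1$, $q+1$ and each pair $\{1+j,1-j\}$. It maps the pairs $\{2j-1,2j\}$ onto the pairs $\{2j,2j+1\}$. So, if we replace the edges $y_{2j-1}y_{2j}$ by the pairs $y_{2j}y_{2j+1}$, we again obtain a path from $y_1$ to $y_{q+1}$ on the same vertices. All these pairs except $y_{2q}y_1$ are edges of $C_x$. In place of this last pair, go from $y_{2q}$ to $x$, along $C$ without its port to $x'$, and then to $y_1$. This absorbs $C$ into $S$. Different excursions yield disjoint subpaths of $S$, so all the given cycles can be absorbed at once.\epf

\subsection{Covering the remaining vertices}\label{sub-cover}

\noindent{\em Proof of Theorem \ref{thmS}: }
We use the notation of Proposition \ref{spine}. Put $L=\lceil\omega/\beta^4\rceil$ and $\eta=1/L$. Give each $v\in B$ a level $\lambda(v)\in\{1,\ldots,L\}$, independently and uniformly. Call an edge $u^+v^-$ inside $W$ {\it allowed} unless $u,v\in B$ and $\lambda(v)\neq\lambda(u)+1$. We shall find a perfect matching of $W$ that consists of allowed edges.

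Define
\[\mu_1(uv)=\begin{cases}(1-\eta)L\,\mu(uv)\,\one[\lambda(v)=\lambda(u)+1]&\mbox{if }u,v\in B,\\(1-\eta)\,\mu(uv)&\mbox{otherwise.}\end{cases}\]
For $a\in B^+\cup B^-$, put $\delta(a)=1-\partial\mu_1(a)$, and let $\sigma_a$ be the uniform distribution on the edges from $a$ to $W_0$. Put
\[\mu_2=\mu_1+\sum_{a\in B^+\cup B^-}\delta(a)\sigma_a\qquad\mbox{and}\qquad\zeta=\mu-\mu_2.\]
Then $\mu_2$ is supported on allowed edges, and $\partial\zeta$ vanishes outside $W_0$. On each edge, $\E\mu_1$ equals $(1-\eta)\mu$ or $(1-\eta)^2\mu$. Hence $0\leq\E\delta(a)\leq2\eta$ and $k\|\E\zeta\|=O(\eta/\beta)$.

Call the vertices $v^+$ with $\lambda(v)=L$ and the vertices $v^-$ with $\lambda(v)=1$ {\it extreme}. An extreme vertex $a$ always satisfies $0\leq\delta(a)\leq1$. Now let $a=v^\pm$ with $v\in B$, and condition on a value of $\lambda(v)$ for which $a$ is not extreme. Then $\partial\mu_1(a)$ is a sum of independent terms in $[0,2L/k]$ with mean $1-\eta$. So, by Chernoff's bound, each of the following statements about a vertex $a$ of $\GG$ fails with probability at most $\exp(-k/\omega^{O(1)})$:
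\begin{itemize}
\item if $a\in B^+\cup B^-$ is not extreme, then $0\leq\delta(a)\leq2\eta$;
\item $a$ has at most $2\eta k$ extreme neighbours.
\end{itemize}
For $a=x^\pm$, these statements and the values of $\zeta$ at $a$ depend only on the levels within distance $2$ of $x$. So Lemma \ref{smooth} gives an outcome in which all the statements hold, together with a weighting $\varphi$.

For $a\in W_0$ we have $\partial\mu_1(a)=1-\eta$, and the sum of $\delta$ over the neighbours of $a$ in $B^+\cup B^-$ is at most $4\eta k$. Hence $\|\partial\zeta\|\leq\eta+4\eta/\beta$, and so $k\|\varphi\|=O(t\eta/\beta)$. By Lemma \ref{reroute}, there is a weighting $\psi$ inside $W_0$ with $\partial\psi=\partial\zeta$ and
\[k\|\psi\|=O(t\eta/\beta^4)=O(t/\omega)=o(1).\]

We have $\mu_2\geq0$ everywhere, and $\mu_2\geq1/(4k)$ inside $W_0$. So $\mu_2+\psi$ is non-negative and supported on allowed edges, and $\partial(\mu_2+\psi)=\one_W$. As $\GG$ is bipartite, Hall's theorem gives a perfect matching of $W$ by allowed edges.

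This matching and the ports together give every vertex outside $S$ exactly one outgoing and one incoming arc. So they partition $V(\Gamma)\setminus V(S)$ into directed cycles. Levels increase along allowed arcs inside $B$, so each of these cycles meets $X\cup Y$, and hence contains a port. By Proposition \ref{spine} (1), $\Gamma$ is Hamiltonian.\epf

\section{Proof of Theorem \ref{main}}

\noindent{\em Proof of Theorem \ref{main}: }
Complete graphs on at least three vertices are Hamiltonian. For $D\geq2$, the first statement follows from Theorem \ref{thmC}, Corollary \ref{corL} and Theorem \ref{thmS}. A distance-regular graph with $k\leq2$ is a cycle, $K_1$ or $K_2$. By Theorem \ref{known} (1), there are only finitely many with $3\leq k<k^*$. This proves the second statement.\epf

\end{document}
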